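# Instanton for random advection at small roughness: high-order exponents in a fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A passive scalar is advected by Kraichnan's incompressible white-in-time flow with roughness exponent $\xi$. In every dimension $d\ge2$ we prove that its structure-function exponents obey $\xi\zeta_p\to F(x)$ as $\xi\to0$ and $p\xi\to x$. The function $F$ is the least action, per logarithm of scale, of a deterministic advection–diffusion problem. It equals $x-x^2/[2(d+2)]+O(x^3)$ at small $x$ and is of order $\ln x$ at large $x$.

## 1. Introduction

Kraichnan's model [1] describes a scalar carried by a Gaussian incompressible flow, white in time, whose spatial increments have variance proportional to $r^\xi$. In the convective interval the structure functions behave as $S_p(r)\propto r^{\zeta_p}$, with $\zeta_2=2-\xi$. Higher exponents have been computed perturbatively in two cases: i) large dimension [2]; ii) small $\xi$ [3]. Both give

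$$\zeta_p\approx\frac p2(2-\xi)-\frac{\xi\,p(p-2)}{2(d+2)},\tag{1.1}$$

as long as the last term is a small correction. At small $\xi$ this requires $p\xi\ll d$.

Higher orders call for a saddle point, or instanton [4]. Chertkov [5] applied the method to $p$ particle trajectories in a fixed dimension. For $\xi>1$ he obtained a finite limit $\zeta_\infty$. For $\xi<1$ fluctuations overwhelmed his saddle points, and the method gave no answer. Balkovsky and Lebedev [6] found a saddle point with weak fluctuations when $d\zeta_2\gg1$. Their exponents follow a parabola and then stay constant. Dombre [7] related zero modes to instantons by assuming a Bose-like condensation of particles. In the lowest approximation he found growth like $\ln p$ in two dimensions.

None of these calculations is a proof, and rigorous work on the exponents of this model has mainly concerned $p=2$ [8]. For a different problem, a steady scalar in a frozen flow, Armstrong and Zahedi [9] recently proved the analogue of (1.1) for orders up to nearly $\xi^{-1/2}$. There the anomaly is still a small correction.

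Here we prove an instanton formula that holds in every fixed dimension, at orders where the anomaly is as large as the normal term. As $\xi\to0$ with $p\xi\to x>0$,

$$\zeta_p=\frac{F(x)+o(1)}{\xi},$$

where $F$ is given by the variational problem (2.5). The formula covers the whole crossover from the parabola (1.1) to logarithmic growth.

The small parameter arises because one octave of wave numbers carries a fraction of order $\xi$ of the eddy diffusivity. Seen from a given scale, much smaller eddies act as a deterministic diffusivity and much larger ones as uniform sweeping. Comparable eddies act as a noise of variance $\xi$, and a moment of order $1/\xi$ selects a large deviation of this noise. The same double scaling is used for operators of large charge in field theory [10]. Large deviations for transport noise over a fixed range of scales were studied in [11].

The difficulty is that $\zeta_p$ is defined by $r\to0$ at fixed $\xi$, so the number of scales is infinite before the noise becomes small. We bound $\zeta_p$ from both sides by quantities involving a single block of scales, with constants independent of $\xi$ and $p$.

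Section 2 states the result and prepares this reduction. Section 3 treats the deterministic problem, and Section 4 controls the fluctuations. Section 5 discusses the range of validity. Appendices A and B evaluate $F$ at small and large $x$.

## 2. Formulation of the problem

### A. Model and result

The scalar solves, in the Stratonovich sense and with $\theta(0,\cdot)=0$,

$$(\partial_t+v\cdot\nabla-\kappa\Delta)\theta=f.\tag{2.1}$$

The fields $f$ and $v$ are independent, centred and Gaussian. The source has covariance $\delta(t-t')\chi(y-y')$, where $\chi\not\equiv0$ is a radial Schwartz function. The velocity has covariance

$$2\delta(t-t')\,\xi c_d\int_{k_0<|k|<k_1}\Pi(k)\,e^{ik\cdot(y-y')}\frac{dk}{|k|^{d+\xi}},\qquad c_d=\frac{d}{(d-1)|S^{d-1}|},\tag{2.2}$$

where $\Pi(k)$ projects orthogonally to $k$. The prefactor only fixes the unit of time. Without cutoffs, the modes $|k|>1/s$ give the eddy diffusivity $s^\xi$.

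We take $\xi\le\frac12$, $k_0\le1$ and $\kappa\ge k_1^{-\xi}$. With the cutoffs in place, $v$ is smooth in space and generates a volume-preserving flow [12].

The structure function $S_p(r)$ is obtained from $E|\theta(T,r\mathbf e)-\theta(T,0)|^p$, $|\mathbf e|=1$, by letting $T\to\infty$ and then $k_0,\kappa\to0$. We show that every sequence of cutoffs has a subsequence along which the limit exists. Our bounds hold for every such limit. The symbol $\zeta_p$ denotes any limit point of $\ln S_p(r)/\ln r$ as $r\to0$.

A *control* is a real divergence-free field $u=c(t)+\int\hat u(t,k)e^{ik\cdot y}dk$, where $c$ and $\hat u$ are bounded and measurable, and $\hat u$ is supported in a compact set of nonzero $k$. Its action is

$$A_t(u)=\frac14\int_0^t\|u\|^2dt',\qquad\|u\|^2=\frac1{c_d}\int|k|^d|\hat u|^2dk.\tag{2.3}$$

For $d=2$ this is $(16\pi)^{-1}\iint(\operatorname{curl}u)^2$. The deterministic equation is

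$$(\partial_t+u\cdot\nabla-\Delta)\vartheta=0.\tag{2.4}$$

**Theorem.** *Let $d\ge2$ and $x>0$. The limit*

$$F(x)=\lim_{r\to0}\frac1{\ln(1/r)}\inf_{u,\vartheta}\Big[A_1(u)-x\ln\big|\vartheta(1,r\mathbf e)-\vartheta(1,0)\big|\Big]\tag{2.5}$$

*exists, the infimum being over controls and solutions of (2.4) with $|\vartheta|\le1$. For each $\epsilon>0$ there is $\delta>0$ such that, whenever $\xi<\delta$ and $|p\xi-x|<\delta$,*

$$c\,r^{p(F(x)/x+\epsilon)}\le S_p(r)\le C\,r^{p(F(x)/x-\epsilon)}\qquad(0<r\le1),\tag{2.6}$$

*with $c,C>0$ independent of $r$. In particular, $\xi\zeta_p\to F(x)$.*

*The function $F$ is concave and strictly increasing. With constants depending only on $d$,*

$$F(x)=x-\frac{x^2}{2(d+2)}+O(x^3)\quad(x\to0),\tag{2.7}$$

$$c\ln(1+x)\le F(x)\le C\ln(1+x)\quad(x>0).\tag{2.8}$$

### B. Structure functions as seminorms

Let $\mathcal M$ be the space of finite signed measures with zero mass and finite first moment. We write $(\nu,\varphi)=\int\varphi\,d\nu$, $\langle y\rangle=(1+|y|^2)^{1/2}$, and $\tilde\nu$ for the Fourier transform. The mass-preserving dilation is $\nu^{[s]}(y)=s^{-d}\nu(y/s)$. Spatial norms are $\|\cdot\|_q$, and $\|X\|_{(p)}=(E|X|^p)^{1/p}$. For $0<h<1$ put

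$$W_h(\nu)=\sup\{(\nu,\varphi):|\varphi(a)-\varphi(b)|\le|a-b|^h\}.$$

Let $\nu_t$ solve (2.1) with $f=0$ and $\nu_0=\nu$. Given $v$, the variable $(\nu,\theta(T))$ is Gaussian. By time reversal its variance has the law of $\int_0^T\|\nu_t\|_\chi^2dt$, where $\|\nu\|_\chi^2=(\nu,\chi*\nu)$. Its $p$-th absolute moment is therefore a $p$-dependent constant times $N_T(\nu)^p$, where

$$N_T(\nu)=\Big\|\Big(\int_0^T\|\nu_t\|_\chi^2\,dt\Big)^{1/2}\Big\|_{(p)}.$$

Since $v$ has independent increments in time,

$$N_T(\nu)\le N_t(\nu)+\|N_T(\nu_t)\|_{(p)},\qquad N_\infty(\nu)\ge\|N_\infty(\nu_t)\|_{(p)}.\tag{2.9}$$

Smoothness of the flow gives $N_T(\delta_a-\delta_b)\le C_T\min(1,|a-b|)$, with a constant depending on the cutoffs.

Call a seminorm $N$ on $\mathcal M$ *admissible* if it is invariant under Euclidean motions and is a supremum of seminorms, each bounded by a multiple of some $W_h$. Such seminorms obey Minkowski's inequality for the superpositions used below. In particular, $N(g*\nu)\le\|g\|_1N(\nu)$ for Schwartz $g$. Each $N_T$ is admissible. We write $\sigma(r)=N(\delta_{r\mathbf e}-\delta_0)$.

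Fix a radial Schwartz function $\Phi$ with $0\le\tilde\Phi\le1$, $\tilde\Phi=1$ for $|k|\le1$, and $\tilde\Phi=0$ for $|k|\ge2$. Put

$$\phi=\Phi-\Phi^{[2]},\qquad m(\nu,\ell)=\ell^d\|\phi^{[\ell]}*\nu\|_\infty.$$

Thus $m(\nu,\ell)$ is the amplitude of $\nu$ at scale $\ell$.

**Lemma 1.** *Let $N$ be admissible and $0<h<1$.*

*(a) $N(\nu)\le W_h(\nu)\sup_r\sigma(r)/r^h$. Also $N(\nu^{[s]})\le C_\nu\sigma(r)$ for $s\le r$.*

*(b) $\sup_r\sigma(r)/r^h\le C_h\sup_sN(\phi^{[s]})/s^h$, with $C_h$ independent of $N$.*

*(c) There is $C_0$, depending only on $\phi$, with the following property. Suppose that $N(\phi^{[R]})>0$ for some $R$, and that for some $\nu\in\mathcal M$, $\beta>0$ and $\ell>4$,*

$$N(\phi^{[s]})\ge\beta N(\nu^{[s]})\ \text{ for all }s>0,\qquad\beta\,m(\nu,\ell)\ge C_0\ell^{-h}.$$

*Then $\sigma(r)\ge cr^h$ for $r\le1$.*

*Proof.* (a) If $\pi$ couples the positive and negative parts of $\nu$, then $N(\nu)\le\int\sigma(|a-b|)d\pi$. Kantorovich duality gives the first bound. Since $d\ge2$, a vector of length $r'$ is a sum of at most $2+r'/r$ vectors of length $r$. Hence $\sigma(r')\le(2+r'/r)\sigma(r)$, which gives the second.

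(b) Decompose

$$\delta_a-\delta_b=\sum_{s\in2^{\mathbb Z}}\phi^{[s]}*\Phi^{[s/2]}*(\delta_a-\delta_b).$$

The convolution of the last two factors has $L^1$ norm at most $C\min(1,|a-b|/s)$. Summing over $s$ proves the claim.

(c) We use Calderón's reproducing formula [13]. Translate $\nu^{[1/\ell]}$ so that the supremum defining $m$ is attained at the origin, and average it over rotations. The resulting radial measure $\bar\nu$ satisfies

$$|\phi*\bar\nu(0)|=m(\nu,\ell),\qquad N(\bar\nu^{[s]})\le N(\nu^{[s/\ell]}).$$

Define $\psi$ by $\tilde\psi=|k|^d\tilde\phi$. Taking Fourier transforms verifies that, for every $R$,

$$\frac{(2\pi)^d}{|S^{d-1}|}\,(\phi*\bar\nu)(0)\;\phi^{[R]}=\int_{R/4}^{4R}\phi^{[R]}*\psi^{[s]}*\bar\nu^{[s]}\,\frac{ds}s.$$

Therefore

$$m(\nu,\ell)N(\phi^{[R]})\le C\sup\{N(\nu^{[s]}):R/(4\ell)\le s\le4R/\ell\}.$$

With $C_0=8C$, some $s$ in this interval satisfies

$$N(\phi^{[s]})\ge4\ell^{-h}N(\phi^{[R]})\ge(s/R)^hN(\phi^{[R]}).$$

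Iteration gives scales $s_n\to0$, with bounded consecutive ratios, at which $N(\phi^{[s_n]})\ge cs_n^h$. Part (a) finishes the proof. ∎

## 3. Saddle-point approximation

Fix $x>0$, and let $\nu^u_t$ solve (2.4) with initial value $\nu$. Define

$$N_{\rm cl}(\nu)=\sup_ue^{-A_1(u)/x}\|\nu_1^u\|_1,\qquad h_*=\liminf_{r\to0}\frac{\ln\sigma_{\rm cl}(r)}{\ln r}.$$

For a fixed control, the usual gradient estimate gives $\|\nu^u_t\|_1\le C_ut^{-h/2}W_h(\nu)$ for $t\le1$. Hence $N_{\rm cl}$ is admissible.

By duality and time reversal, the infimum in (2.5) equals $-x\ln\sigma_{\rm cl}(r)$. So $F=xh_*$, once the lower limit is shown to be a limit. The action is invariant under parabolic scaling, and thus

$$N_{\rm cl}(\nu^{[s]})=\sup_ue^{-A_t(u)/x}\|\nu^u_t\|_1,\qquad t=s^{-2}.\tag{3.1}$$

Appendix A shows that $h_*<1$ for small $x$, and Appendix B that $h_*>0$ for large $x$. Neither uses Section 3B or Section 4. Since $h_*$ is nonincreasing in $x$, we have $0<h_*<1$ for all $x$.

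### A. Localization

Split $u=u_<+u_>$ at $|k|=1$, including $c(t)$ in $u_<$. Passing to the frame $\dot z=u_<(t,z)$ translates the solution and preserves the action. We may therefore assume $u_<(t,0)=0$. The Cauchy–Schwarz and Sobolev inequalities then give

$$|u_<(y)|\le C\|u\|\sqrt{\ln(2+|y|)},\qquad\|u_>\|_q\le C_q\|u\|\quad(2\le q<\infty).\tag{3.2}$$

Let $\mathcal H$ be the completion of such fields in $\|\cdot\|$. The squared dual norm of a vector density $J$ is

$$Q(J)=c_d\int\Big|\Pi(k)\int J(y)\big(e^{ik\cdot y}-1_{|k|<1}\big)dy\Big|^2\frac{dk}{|k|^d}.\tag{3.3}$$

Let $\mu_t$ be a probability solution of (2.4), and put $\rho=(\mu_t,\langle y\rangle^q)^{1/q}$ with $q>d$. For $0<\epsilon\le\frac12$, Hölder's inequality and (3.2) give

$$\dot\rho\le C/\rho+C\|u\|\big(\rho^\epsilon+\|\mu_t\|_\infty^{1/q}\big).\tag{3.4}$$

Nash's bound $\|\mu_t\|_\infty\le Ct^{-d/2}$ holds uniformly over divergence-free drifts [14]. Divide (3.4) by $\rho^\epsilon$ and integrate. The first term matters only while $\rho\ge\sqrt{1+t}$, and Cauchy–Schwarz bounds the second. We obtain

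$$\sup_{t'\le t}\rho(t')\le C\big[(1+t)(1+A_t)\big]^{1/2+\epsilon},\tag{3.5}$$

with $C$ depending on $d$, $q$, $\epsilon$ and $\rho(0)$. This also controls the tails of $\nu^u_t$, which is dominated by the solution started from $|\nu|$.

We shall need drifts $u\in L^2(0,t;\mathcal H)$. For these, (2.4) has at most one weak solution bounded in $L^1\cap L^\infty$. Indeed, $u\nu^u$ is locally square integrable, and hence so is $\nabla\nu^u$. The energy identity then holds with a spatial cutoff, which (3.2) allows us to remove.

By weak compactness, solutions for controls converging to $u$ converge weakly to this solution. The $L^1$ norm is lower semicontinuous under this convergence, and $W_h$ is continuous by (3.5). For Schwartz initial data, admitting such drifts therefore changes none of our suprema.

### B. One block of scales

**Lemma 2.** *Let $\nu_0=\phi$.*

*(a) If $0<h<h_*$, then $\sup_ue^{-A_t(u)/x}W_h(\nu^u_t)\to0$ as $t\to\infty$.*

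*(b) If $h_*<h<1$, then for every $K$ there are a control $u$, a time $t$ and $\ell>4$ such that $e^{-A_t(u)/x}m(\nu^u_t,\ell)>K\ell^{-h}$.*

*Proof.* (a) Take $h<h'<h_*$. Lemma 1(a) and (3.1) give $\|\nu^u_t\|_1\le Ce^{A_t/x}t^{-h'/2}$ for $t\ge1$. By Hölder's inequality and (3.5),

$$W_h(\nu^u_t)\le\int\langle y\rangle^h|\nu^u_t|\le C\big(e^{A_t/x}t^{-h'/2}\big)^{1-h/q}\big[t(1+A_t)\big]^{h(1/2+\epsilon)}.$$

After multiplication by $e^{-A_t/x}$, the dependence on $A_t$ is bounded. The power of $t$ is negative when $q$ is large and $\epsilon$ is small.

(b) Suppose the claim fails for some $K\ge1$. We use Fourier splitting [15]. Take $T$ large, and put $\ell=T^{1/2-\epsilon}$ and $R=T^{1/2+\epsilon}$.

Assume first that $A=A_T(u)\le x\ln T$. For all $t\le T$, (3.5) with a large $q$ gives

$$\|\nu^u_t\|_1\le CR^{d/2}\|\nu^u_t\|_2+C/T.\tag{3.6}$$

Summing the assumed bound over the scales $2^j\ell$, $j\ge0$, gives

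$$\|\Phi^{[\ell]}*\nu^u_t\|_\infty\le b:=Ce^{A/x}\ell^{-d-h}.$$

Since $1/T\le bR^d$, these two estimates imply

$$(\nu^u_t,\Phi^{[\ell]}*\nu^u_t)\le\tfrac12\|\nu^u_t\|_2^2+Cb^2R^d.$$

Now $\|\nabla\nu\|_2^2\ge\ell^{-2}[\|\nu\|_2^2-(\nu,\Phi^{[\ell]}*\nu)]$. The energy identity therefore yields

$$\|\nu^u_T\|_2^2\le Ce^{-T/\ell^2}+Cb^2R^d.$$

Substitution in (3.6) gives

$$\|\nu^u_T\|_1\le Ce^{A/x}T^{-h/2+(2d+1)\epsilon}.$$

This bound is trivial if $A>x\ln T$, so it holds for every control. By (3.1) and Lemma 1(b), $h_*\ge h-(4d+2)\epsilon$. For small $\epsilon$ this is a contradiction. ∎

Controls can be concatenated, and the $L^1$ norm does not increase in time. Hence

$$N_{\rm cl}(\phi^{[s]})\ge e^{-A_t(u)/x}N_{\rm cl}\big((\nu^u_t)^{[s]}\big)\quad\text{for all }s.$$

Lemmas 2(b) and 1(c) now give $\sigma_{\rm cl}(r)\ge cr^h$ for every $h\in(h_*,1)$. The limit (2.5) therefore exists and equals $xh_*$.

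As a limit of infima of affine functions of $x$, $F$ is concave. It tends to infinity by Appendix B, so it is strictly increasing.

## 4. Account for fluctuations

### A. The moving frame

Fix a scale $s$. Let $\kappa_s$ be the sum of $\kappa$ and the eddy diffusivity of the modes $|k|>1/s$. The condition $\kappa\ge k_1^{-\xi}$ gives $\kappa_s\ge\min(s,1/k_0)^\xi$.

Measure length in units of $s$ and time in units of $\tau_s=s^2/\kappa_s$. The spectrum becomes

$$\xi c_d\,\Pi(k)\,w(k)|k|^{-d},\qquad0\le w(k)\le\max(1,|k|^{-\xi}).\tag{4.1}$$

Molecular diffusion and the modes $|k|>1$ now give a total diffusivity of exactly one. We call this a *rescaled model*.

Remove the sweeping by passing to the frame $dZ=v_<(dt,Z)$. The field $v(dt,\cdot+Z_t)$ has the same deterministic covariation as $v$, and hence the same law. In this frame the velocity is therefore distributed as $v-v_<(0)$. Neither $W_h$ nor $N_T$ is affected by the translation. Itô's formula gives

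$$d(\nu_t,\varphi)=(\nu_t,\mathcal K:\nabla^2\varphi)\,dt+dM^\varphi_t,\qquad d\langle M^\varphi\rangle=2\xi\,Q_w(\nu_t\nabla\varphi)\,dt.\tag{4.2}$$

Here $M^\varphi$ is a martingale, $Q_w$ is (3.3) with the extra weight $w(k)$, and

$$\mathcal K(y)=I+\xi c_d\int_{|k|<1}|e^{ik\cdot y}-1|^2\,\Pi(k)\,w(k)\frac{dk}{|k|^d}.$$

Uniformly over rescaled models, $\mathcal K\ge I$, $\mathcal K(0)=I$ and $|\nabla\mathcal K|\le C\xi$. Moreover,

$$Q_w(J)\le Q(J)+C\xi\,\big\||y|J\big\|_1^2,\qquad Q(J)\le C\|J\|_2^2+C\big\||y|J\big\|_1^2.\tag{4.3}$$

**Lemma 3.** *Fix $t$ and $h\in(0,1)$, and let $\nu_0=\phi$. Along any sequence of rescaled models with $\xi\to0$ and $p\xi\to x$,*

$$\limsup\|W_h(\nu_t)\|_{(p)}\le\sup_ue^{-A_t(u)/x}W_h(\nu^u_t).$$

*Proof.* Let $\mathcal B$ consist of the functions whose $L^1$ and $L^\infty$ norms do not exceed those of $\phi$. In the weak-\* topology of $L^\infty$ it is compact and metrizable. By incompressibility the solution is a random element of $C([0,t];\mathcal B)$.

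For compactly supported $\varphi$, the drift in (4.2) is bounded and $d\langle M^\varphi\rangle\le C_\varphi\xi\,dt$. The exponential martingale inequality, applied to a countable dense family of $\varphi$, gives exponential tightness at speed $1/\xi$.

For $\varphi\in C_c^\infty([0,t]\times\mathbb R^d)$ put

$$L_\varphi=(\nu_t,\varphi_t)-(\phi,\varphi_0)-\int_0^t(\nu,\partial_{t'}\varphi+\Delta\varphi)\,dt',\qquad\Gamma_\varphi=L_\varphi-\int_0^tQ(\nu\nabla\varphi)\,dt'.$$

The functional $\Gamma_\varphi$ is continuous on path space. Indeed, each Fourier coefficient of $\nu\nabla\varphi$ is continuous, and the modes $|k|>K$ contribute at most $C_\varphi K^{-d}$ to $Q$.

By (4.2) and (4.3), the exponential martingale of $M^\varphi/\xi$ gives $Ee^{\Gamma_\varphi/\xi}\le C_\varphi$. As in [16], cover a compact set by finitely many sets $\{\Gamma_\varphi>c\}$ and apply Chebyshev's inequality. Together with tightness, this proves the large-deviation upper bound with rate $\mathcal I=\sup_\varphi\Gamma_\varphi$.

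Suppose a path starting at $\phi$ has $\mathcal I<\infty$. Rescaling $\varphi$ shows that $L_\varphi^2\le4\mathcal I\int Q(\nu\nabla\varphi)dt'$. By the Riesz theorem there is $u\in L^2(0,t;\mathcal H)$ with

$$L_\varphi=\iint u\cdot\nu\nabla\varphi,\qquad A_t(u)\le\mathcal I.$$

By uniqueness, the path is $\nu^u$.

The functions in $\mathcal B$ with zero mass and $\int\langle y\rangle|\nu|\le R$ form a compact set $\mathcal B_R$. Since $h<1$, $W_h$ is continuous on it. Thus $g=W_h(\nu_t)1_{\mathcal B_R}(\nu_t)$ is bounded and upper semicontinuous. The upper half of Varadhan's lemma [17] gives

$$\limsup\xi\ln Eg^p\le\sup(x\ln g-\mathcal I).$$

This is the required bound for $g$.

It remains to remove the restriction to $\mathcal B_R$. Let $\mu$ be the solution started from $|\phi|$, and put $Y=(\mu,\langle y\rangle)$, so that $W_h(\nu)\le Y$. By (4.2) and (4.3), $Y$ has drift at most $CY$ and quadratic variation rate at most $C\xi Y^2$. Itô's formula gives

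$$\|Y_t\|_{(2p)}\le Ce^{C(1+p\xi)t}.$$

Hence $\|Y_t1_{Y_t>R}\|_{(p)}\le\|Y_t\|_{(2p)}^2/R\le C/R$. Let $R\to\infty$. ∎

### B. Upper bound for the structure function

Let $0<h<h_*$. By Lemmas 2(a) and 3 we can choose $t$, and then $\delta$, so that

$$\|W_h(\nu_t)\|_{(p)}\le\frac1{2C_h}$$

in every rescaled model with $\xi<\delta$ and $|p\xi-x|<\delta$. We also require $h\le1-\xi/2$.

Return to the original units and put $B_T=\sup_sN_T(\phi^{[s]})/s^h$. This is finite while the cutoffs are in place. The first inequality in (2.9) and Lemma 1(a),(b) give

$$N_T(\phi^{[s]})\le N_{t\tau_s}(\phi^{[s]})+\tfrac12B_Ts^h.$$

The $L^1$ and $L^2$ norms do not increase, so the solution started from $\phi^{[s]}$ obeys $\|\nu_{t'}\|_\chi^2\le C\min(1,s^{-d})$. Also $\tau_s\le s^{2-\xi}$ for $s\le1$, and $\tau_s\le s^2$ for $s\ge1$. Hence $N_{t\tau_s}(\phi^{[s]})\le C\sqrt t\,s^h$ for all $s$.

It follows that $B_T\le2C\sqrt t$. Letting $T\to\infty$ gives

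$$N_\infty(\nu)\le CW_h(\nu),\tag{4.4}$$

uniformly in the cutoffs. This proves the upper bound in (2.6).

The space $(\mathcal M,W_h)$ is separable. By (4.4), every sequence of cutoffs has a subsequence along which $N_\infty$ converges pointwise to an admissible seminorm $N$. In particular $S_p$ converges, and it is proportional to $\sigma^p$.

### C. Lower bound for the structure function

Let $h_*<h<1$, and keep (4.4) with the exponent $h'=h_*/2$. Choose $u,t,\ell$ from Lemma 2(b) with $K=2C_0$, in the frame where $u_<(t',0)=0$.

Fix $s$ and pass to the rescaled model in the moving frame. As the cutoffs are removed, $w\to|k|^{-\xi}$ uniformly on the support of $\hat u$.

Shift the mean of the Gaussian velocity by $u$. The Cameron–Martin density of this shift has $L^{p/(p-1)}$ norm

$$\exp\frac{A^w}{\xi(p-1)},$$

where $A^w$ is $A_t(u)$ with the extra weight $1/w(k)$. The second inequality in (2.9), followed by the inequalities of Hölder and Jensen, gives

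$$N_\infty(\phi^{[s]})\ge e^{-A^w/[\xi(p-1)]}N_\infty(\bar\nu^{[s]}).\tag{4.5}$$

Here $\bar\nu$ is the mean of $\nu_t$ under the shifted law. It is the image of $\phi$ under the diffusion with generator $\mathcal K:\nabla^2+u\cdot\nabla$.

The matrices $\sqrt{\mathcal K}$ are uniformly Lipschitz. As the cutoffs are removed, they converge locally uniformly to a limit that does not depend on $s$. That limit tends to $I$ as $\xi\to0$. Driving all these diffusions with one Brownian motion shows that $\bar\nu$ converges in $W_{h'}$ in both limits.

By (4.4) we may pass to the first limit in (4.5). For every $s$,

$$N(\phi^{[s]})\ge\beta_\xi N(\bar\nu_\xi^{[s]}),$$

where neither $\beta_\xi$ nor $\bar\nu_\xi$ depends on $s$. As $\xi\to0$ and $p\xi\to x$,

$$\beta_\xi\to e^{-A_t(u)/x},\qquad m(\bar\nu_\xi,\ell)\to m(\nu^u_t,\ell).$$

Thus $\beta_\xi m(\bar\nu_\xi,\ell)\ge C_0\ell^{-h}$ when $\delta$ is small.

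Finally, choose $R$ with $\|\phi^{[R]}\|_\chi>0$. Since $p\ge2$, Jensen's inequality in the model rescaled at $R$ gives

$$N_\infty(\phi^{[R]})^2\ge\tau_R\int_0^\infty\|(E\nu_{t'})^{[R]}\|_\chi^2\,dt'.$$

In the moving frame $(E\nu_{t'})^{[R]}\to\phi^{[R]}$ in $\|\cdot\|_\chi$ as $t'\to0$, uniformly in the cutoffs. Also $\tau_R\to R^{2-\xi}$. Hence $N(\phi^{[R]})>0$.

Lemma 1(c) now gives $\sigma(r)\ge cr^h$, which is the lower bound in (2.6). Together with the appendices, this proves the theorem. ∎

## 5. Conclusion

The criterion of applicability is $\xi\ll1$ with $p\xi$ fixed. No largeness of $d$ is needed, and no ansatz for the saddle point is made. In particular, the soft rotation mode that complicates the calculations in [5,6] is handled by the rotation average in Lemma 1(c).

The expansion (2.7) agrees with (1.1) at $p=x/\xi$. At small $\xi$, the large-dimension result [6] reads $\xi\zeta_p=x-x^2/(2d)$ for $x<d$, followed by a plateau at $d/2$. By (2.8), $F$ has no plateau in any fixed dimension and eventually exceeds that value. The logarithmic growth suggested in [7] for $d=2$ holds, in the present limit, for all $d\ge2$.

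Several questions remain. We have no closed form for $F$ and no rate of convergence in $\xi$. We have not shown that optimal controls are self-similar. The theorem concerns the range $\xi<1$ left open in [5], and it does not determine $\zeta_\infty$ for $\xi>1$.

## Appendix A. Weak instanton: small $x$

Use self-similar variables and polynomial weights, as in [18]:

$$\tau=\ln(1+t),\qquad u=e^{-\tau/2}U(\tau,e^{-\tau/2}y),\qquad\nu^u_t=e^{-(d+1)\tau/2}V(\tau,e^{-\tau/2}y).$$

Then $A=\frac14\int\|U\|^2d\tau$, $\|\nu^u_t\|_1=e^{-\tau/2}\|V\|_1$, and

$$\partial_\tau V=\mathcal LV-\operatorname{div}(UV),\qquad\mathcal L=\Delta+\tfrac12y\cdot\nabla+\tfrac{d+1}2.$$

A change of frame gives $U_<(\tau,0)=0$.

Let $G=(4\pi)^{-d/2}e^{-|y|^2/4}$, so that $\mathcal L\nabla G=0$. Write $V=-P\cdot\nabla G+\eta$ with $P=\int yV$. The remainder $\eta$ has zero mass and zero dipole moment, and

$$\dot P=\int UV,\qquad\partial_\tau\eta=\mathcal L\eta-\operatorname{div}J,\qquad J=UV-G\dot P.$$

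Introduce

$$\|\eta\|_+^2=\int\langle y\rangle^{d+5}\eta^2dy,\qquad\|\eta\|_-^2=\int|k|^{-d-3}|\tilde\eta|^2dk,\qquad\mathcal D=\|\eta\|_+^2+\|\nabla\eta\|_+^2.$$

The bounds (3.2) and the embedding $H^1\subset L^{2d/(d-1)}$ give

$$|\dot P|+\|\langle y\rangle^{-1}J\|_+\le C\|U\|(|P|+\sqrt{\mathcal D}).$$

Since $\int J=0$, we also have $\|\operatorname{div}J\|_-\le C\|\langle y\rangle^{-1}J\|_+$. Integration by parts yields

$$\frac d{d\tau}\|\eta\|_-^2\le-\tfrac12\|\eta\|_-^2+C\|U\|\,\|\eta\|_-(|P|+\sqrt{\mathcal D}),$$

$$\frac d{d\tau}\|\eta\|_+^2\le-\mathcal D+C\|\eta\|_2^2+C\|U\|\,\|\eta\|_+(|P|+\sqrt{\mathcal D}).$$

In the second line, the zeroth-order coefficient produced by $\mathcal L$ tends to $-3/2$ at infinity. By incompressibility, the advection of $\eta$ contributes only $\int\eta^2U\cdot\nabla\langle y\rangle^{d+5}$.

Splitting frequencies gives $C\|\eta\|_2^2\le\frac12\mathcal D+C'\|\eta\|_-^2$. For a large fixed $K$, the functional $\mathcal E=\|\eta\|_+^2+K\|\eta\|_-^2$ therefore obeys

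$$\dot{\mathcal E}\le-c\,\mathcal E+C\|U\|^2(|P|^2+\mathcal E).\tag{A.1}$$

With $\mathbf e=P/|P|$,

$$P\cdot\dot P=-|P|^2\int(\mathbf e\cdot U)\,\partial_{\mathbf e}G+O(\|U\||P|\sqrt{\mathcal E}).\tag{A.2}$$

The integral is bounded in absolute value by $\alpha\|U\|$, with the sharp constant

$$\alpha^2=Q(\mathbf e\,\partial_{\mathbf e}G)=c_d\int\Big(1-\frac{k_1^2}{|k|^2}\Big)k_1^2e^{-2|k|^2}\frac{dk}{|k|^d}=\frac1{4(d+2)}.$$

In this integral $k_1$ is the component of $k$ along $\mathbf e$.

**Lower bound on $h_*$.** By (A.1) and (A.2),

$$\frac d{d\tau}\ln\sqrt{|P|^2+\mathcal E}-\frac{\|U\|^2}{4x}\le\alpha\|U\|+C\|U\|^2-\frac{\|U\|^2}{4x}\le\frac{\alpha^2x}{1-4Cx}.$$

Apply this to $\nu_0=\phi$, using $\|V\|_1\le C\sqrt{|P|^2+\mathcal E}$. Then (3.1) and Lemma 1(b) give $h_*\ge1-2\alpha^2x-Cx^2$.

**Upper bound on $h_*$.** Let $U_1\in\mathcal H$ be the unit field maximizing $-\int(\mathbf e_1\cdot U)\partial_1G$. Take $U=2\alpha xU_1$ and $V(0)=-\partial_1G$. Reflection symmetry keeps $P$ parallel to $\mathbf e_1$.

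For a large fixed $K'$ and small $x$, (A.1) and (A.2) preserve the inequality $\mathcal E\le K'x^2|P|^2$. Consequently

$$\frac d{d\tau}\ln|P|\ge2\alpha^2x-Cx^2,\qquad\|V\|_1\ge c|P|.$$

The action grows at rate $\alpha^2x^2$. Now (3.1) and Lemma 1(a) give $h_*\le1-2\alpha^2x+Cx^2$. This proves (2.7).

## Appendix B. Strong instanton: large $x$

### 1. Two drops: $F\le C\ln x$

The trial flow follows the two-drop picture of [5]. Choose a smooth, compactly supported, divergence-free field $U_0$ that is symmetric under reflection in $\{y_1=0\}$ and equals $\mathbf e_1$ on the ball $|y-2\mathbf e_1|\le1$. In the variables of Appendix A take $U=R\,U_0(y/R)$, so that $\|U\|=R\|U_0\|$.

The solution started from $-\partial_1G$ stays odd in $y_1$. In the half-space $y_1>0$ it is therefore a positive solution with absorption at the boundary.

In self-similar variables a particle has drift $U-y/2$. In the ball $|y-2R\mathbf e_1|<R$ this is an Ornstein–Uhlenbeck drift toward the centre. Counting only particles that remain in the ball gives

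$$\|\nu^u_t\|_1\ge c_Re^{-\Lambda_R\tau},$$

where $\Lambda_R$ is the principal Dirichlet eigenvalue. Testing its Rayleigh quotient with a function equal to one up to radius $R-1$ gives $\Lambda_R\le Ce^{-R^2/5}$. Hence

$$xh_*\le2x\Lambda_R+\tfrac12R^2\|U_0\|^2.$$

Choose $R^2=5\ln x$.

### 2. Overlap of two clouds

Let $\mu^a,\mu^b$ be the solutions started from $\delta_a,\delta_b$. We claim that if $\lambda\ge1$, $|a-b|^2\le\lambda T$ and

$$\int_0^{2T}(t/T)^{1/2}\|u\|^2dt\le C\lambda,\tag{B.1}$$

then

$$\int\min(\mu^a_{2T},\mu^b_{2T})\ge e^{-C_1\lambda}.\tag{B.2}$$

Use $T$ and $\sqrt{\lambda T}$ as the units of time and length. The diffusivity becomes $1/\lambda$, and $\int_0^2t^{1/2}\|u\|^2dt\le C$. Choose the frame with $u_<(t,0)=0$ in which both starting points lie in the unit ball. Let $\mu$ be either solution, and let $H$ denote relative entropy.

On $[0,1]$, let $g$ have the same initial point and drift as $\mu$, but diffusivity $D(t)=\max(1/\lambda,t)$. Thus $g=\mu$ until time $1/\lambda$. Nash's bound gives $\|g_t\|_\infty\le Ct^{-d}$. Inequality (3.4) still holds because $D\le1$, and with $q=8d$ it bounds the moments of $g_t$ by a constant.

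Hence $\operatorname{Ent}(g)=-\int g\ln g$ satisfies

$$\operatorname{Ent}(g_t)\ge d\ln t-C,\qquad\operatorname{Ent}(g_1)\le C.$$

By incompressibility, $\frac d{dt}\operatorname{Ent}(g)=D\int|\nabla g|^2/g$. For $t\ge1/\lambda$, completing the square gives

$$\frac d{dt}H(g|\mu)\le\frac\lambda4\Big(D-\frac1\lambda\Big)^2\int\frac{|\nabla g|^2}g\le\frac\lambda4\,t\,\frac d{dt}\operatorname{Ent}(g).$$

Integration by parts in $t$ yields $H(g_1|\mu_1)\le C\lambda$.

On $[1,2]$, consider the process

$$X_{1+t}=(1-t)X_1+tZ+\sqrt{2/\lambda}\,B_t.$$

Here $X_1$ has law $g_1$, $Z$ is standard Gaussian, $B$ is Brownian, and the three are independent. The density and second moment of $X_{1+t}$ are bounded by constants. Thus (3.2) gives $E|u(X)|^2\le C\|u\|^2$.

The law $g_*$ of $X_2$ is the same for both starting points. Girsanov's formula gives

$$H(g_*|\mu_2)\le H(g_1|\mu_1)+\frac\lambda4E\int_1^2|Z-X_1-u(t,X_t)|^2dt\le C\lambda.$$

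Therefore $\int g_*\ln_+(g_*/\mu_2)\le C\lambda+1$. By Markov's inequality, both $\mu^a_2$ and $\mu^b_2$ exceed $e^{-4(C\lambda+1)}g_*$ on a common set of $g_*$-measure at least $\frac12$. This proves (B.2).

### 3. Contraction: $F\ge c\ln x$

For large $x$ put

$$\lambda=\frac{\ln x}{2C_1},\qquad n=\lceil\lambda\rceil,\qquad T_*=2^{n+1}.$$

Let $|a-b|=1$, $A=A_{T_*}(u)$ and $\nu=\mu^a_{T_*}-\mu^b_{T_*}$.

The sum of the left sides of (B.1) over $T=2,4,\dots,2^n$ is at most $CA$. If $A\le\lambda n$, one of these times satisfies (B.1). Overlap does not decrease in time, so the two clouds then share a mass $\omega=x^{-1/2}$ at time $T_*$. If $A>\lambda n$, set $\omega=0$.

Cancel the shared mass and couple the remainders independently. Jensen's inequality and (3.5) give

$$\ln W_h(\nu)\le-\omega+h\ln[CT_*(1+A)]\le-\omega+C_2h\max(n,A/\lambda).$$

Take $h=\lambda/(2C_2x)$. Since $x^{-1/2}\ge\lambda n/x$ for large $x$, both cases yield

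$$W_h(\nu)\le\varrho\,e^{A/x},\qquad\varrho=e^{-\lambda n/(2x)}<1.\tag{B.3}$$

By scaling, points at distance $r$ obey (B.3) over a time $T_*r^2$, with an extra factor $r^h$.

Fix a control on $[0,1]$, and write $\mu^a_{t,1}$ for the solution at time $1$ started from $\delta_a$ at time $t$. Let $K$ be the least constant such that

$$\|\mu^a_{t,1}-\mu^b_{t,1}\|_1\le Ke^{(A_1-A_t)/x}\Big(\frac{|a-b|}{\sqrt{1-t}}\Big)^h$$

for all $a,b$ and $t<1$. The gradient estimate makes $K$ finite.

Choose $\epsilon>0$ with $\varrho'=\varrho(1-\epsilon)^{-h/2}<1$. If $T_*|a-b|^2\le\epsilon(1-t)$, apply (B.3) first and then the displayed bound at the later time. This gives the bound with the constant $\varrho'K$. Otherwise, the trivial estimate $\|\mu^a_{t,1}-\mu^b_{t,1}\|_1\le2$ gives it with the constant $2(T_*/\epsilon)^{h/2}$.

Hence $K\le2(T_*/\epsilon)^{h/2}$, independently of the control. Therefore $h_*\ge h$, that is, $xh_*\ge c\ln x$. Together with part 1, (2.7) and monotonicity, this proves (2.8).

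## References

1. R. H. Kraichnan, Phys. Fluids **11**, 945 (1968).
2. M. Chertkov, G. Falkovich, I. Kolokolov and V. Lebedev, Phys. Rev. E **52**, 4924 (1995); M. Chertkov and G. Falkovich, Phys. Rev. Lett. **76**, 2706 (1996).
3. K. Gawędzki and A. Kupiainen, Phys. Rev. Lett. **75**, 3834 (1995); D. Bernard, K. Gawędzki and A. Kupiainen, Phys. Rev. E **54**, 2564 (1996).
4. G. Falkovich, I. Kolokolov, V. Lebedev and A. Migdal, Phys. Rev. E **54**, 4896 (1996).
5. M. Chertkov, "Instanton for random advection", chao-dyn/9606011; Phys. Rev. E **55**, 2722 (1997).
6. E. Balkovsky and V. Lebedev, Phys. Rev. E **58**, 5776 (1998).
7. T. Dombre, EPL **91**, 54002 (2010).
8. T. D. Drivas, L. Galeati and U. Pappalettera, arXiv:2509.10211.
9. S. Armstrong and S. Zahedi, arXiv:2612.50939.
10. G. Badel, G. Cuomo, A. Monin and R. Rattazzi, arXiv:1909.01269.
11. L. Galeati and D. Luo, arXiv:2201.09697.
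12. H. Kunita, *Stochastic Flows and Stochastic Differential Equations* (Cambridge University Press, 1990).
13. A. P. Calderón, Studia Math. **24**, 113 (1964).
14. J. Nash, Amer. J. Math. **80**, 931 (1958).
15. M. E. Schonbek, Arch. Rational Mech. Anal. **88**, 209 (1985).
16. C. Kipnis, S. Olla and S. R. S. Varadhan, Comm. Pure Appl. Math. **42**, 115 (1989).
17. A. Dembo and O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed. (Springer, 1998), Sec. 4.3.
18. T. Gallay and C. E. Wayne, Arch. Rational Mech. Anal. **163**, 209 (2002).
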